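\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\sect}[1]{\bigskip\centerline{\bf #1}\nopagebreak\medskip}
\newcommand{\num}[2]{\medskip\noindent #1. {\sl #2}}
\newcommand{\pf}[1]{\medskip\noindent{\sl #1}}

\begin{document}

\centerline{\bf Nondegenerate central configurations and quasi-polynomial systems}
\bigskip
\centerline{12/2026}
\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sl Abstract.} Smale asked in 1970 whether, for almost all masses, all the central configurations of the $n$-body problem are nondegenerate. We consider an attraction proportional to the power $b$ of the distance. For any $n$ and in any dimension, we prove that the answer is yes if $b$ is transcendental, and also for all but finitely many algebraic $b$. Moreover, distinct central configurations then have distinct values of the normalized potential. We also treat masses which are not generic, such as equal masses. For {\sl any} positive masses, the planar potential is a Morse function for all but finitely many $b$. The proofs compare a lower bound for a transcendence degree, which comes from Ax's theorem, with an upper bound, which comes from the positivity of the masses. We do not decide Smale's question at the Newtonian exponent $b=-2$.

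\sect{1. Introduction}

An equilibrium of a conservative system is a critical point of a function. Most of what we can say about it requires the Hessian to be invertible. The equilibrium is then isolated, it survives a change of the parameters, and Morse theory can be used to count it. The central configurations of the $n$-body problem are such critical points. Chazy [Cha] believed that they are always nondegenerate. Palmore [Pal] showed that this fails for special masses. What remains of Chazy's belief is a question of Smale [Sm1]: is it true for almost all masses?

One would like to answer by Sard's theorem. This works if each pair of bodies has its own coupling constant. But the $n(n-1)/2$ coupling constants $m_im_j$ depend on $n$ parameters only, and it is not clear that these unfold every degeneracy. If the masses are prescribed, for example if they are equal, there is no parameter at all.

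Nondegeneracy is stronger than finiteness, which is the subject of Smale's sixth problem [Sm2]. For the planar Newtonian problem, finiteness is due to Hampton and Moeckel [HaM] when $n=4$. When $n=5$ it is due to Albouy and Kaloshin [AlK] for generic masses, and the recent preprints [Tom], [ChT], [LiL] treat all positive masses. For arbitrary $n$ we have Moulton's theorem [Mou] on the line, and Moeckel's generic finiteness theorem [Mo2] in dimension $n-2$.

{\sl The exponent as a parameter.} Albouy and Fu [AlF] replaced Newton's law by a force $r^b$ with $b$ real. They bounded the number of collinear central configurations of three bodies, and they proposed to study the harder conjectures in the same way, as questions on quasi-polynomial systems. Hampton [Ham] advocated a similar program. He, and later Huangfu and Shen [HuS], followed the Morse indices of particular configurations as $b$ varies. Natrup, Wang and Wang [NWW] bounded the number of the planar central configurations which are nondegenerate. Bounds of Khovanskii's type [Kho] do not tell whether there are degenerate ones.

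We show that the quasi-polynomial framework does tell this. Suppose that a degenerate central configuration persists while the exponent varies, or while the masses vary and the exponent is a fixed transcendental number. Ax's theorem [Ax] limits the number of algebraic relations between the mutual distances and their powers. The equations of equilibrium already provide as many relations as are allowed. This is where we need positive masses. The vanishing of the Hessian determinant turns out to be one relation too many.

Our Lemma 5.3 is a functional variant of the Schanuel property for powers of Bays, Kirby and Wilkie [BKW], which they also deduce from Ax's theorem. Am\'endola and Rodriguez [AmR] recently used Ax's theorem in a question on critical points, namely the finiteness of the number of modes of a Gaussian mixture.

\sect{2. Central configurations}

\noindent 2.1. {\sl The equations.} We write $\R_+=\,]0,+\infty[$. The masses $m=(m_1,\dots,m_n)$ are in $\R_+^n$. The positions $x_1,\dots,x_n\in\R^d$ are distinct. The {\sl dimension} $p$ of the configuration $x$ is that of its affine span. We say that $x$ is {\sl central} if there is a $\lambda$ such that
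$$\sum_{j\neq i}m_j|x_i-x_j|^{b-1}(x_i-x_j)=\lambda(x_i-x_G),\qquad i=1,\dots,n,$$
where $x_G$ is the center of mass. The letter $e$ denotes one of the $N=n(n-1)/2$ pairs $\{i,j\}$. We put
$$\alpha=\frac{b+1}{2},\quad \beta=\alpha-1,\quad c_e=m_im_j,\quad s_e=|x_i-x_j|^2,$$
$$U=\sum_e c_es_e^\alpha,\qquad J=\sum_e c_es_e.$$
We exclude $b=\pm1$, so that $\alpha\beta\neq0$. These two values count among the exceptions in our statements. The central configurations are the critical points of the {\sl normalized potential} $\Phi=UJ^{-\alpha}$, which is invariant by the similarities. Reflections count as similarities, and the bodies are labeled.

Each central configuration has a unique rescaling with $U=J$, which we call {\sl normalized}. The normalized central configurations are exactly the critical points of
$$F=U/\alpha-J.\eqno(2.1)$$
They satisfy $\Phi=U^{-\beta}$. So two of them have the same $\Phi$ if and only if they have the same $U$.

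\num{2.2}{Nondegeneracy.} A normalized central configuration is {\sl nondegenerate in $\R^d$} if the kernel of the Hessian of $F$ on $(\R^d)^n$ contains only the infinitesimal isometries. As $F=J^\alpha\Phi/\alpha-J$ and $\beta\neq 0$, it is equivalent to ask that the kernel of the Hessian of $\Phi$ contain only the infinitesimal similarities. With $t_e=s_e^\beta$ and $\omega_e=c_e(t_e-1)$, we have $dF=\sum\omega_e\,ds_e$, and the Hessian of $F$ is
$$H=\beta\sum_e c_et_e\frac{(ds_e)^2}{s_e}+\sum_e\omega_e\,d^2s_e.\eqno(2.2)$$
We say that $x$ is {\sl nondegenerate in its span} if it is nondegenerate in $\R^p$. If $d>p$, the Hessian in $\R^d$ is the direct sum of the Hessian in $\R^p$ and of $d-p$ copies of
$$\Omega(\zeta)=2\sum_{i<j}\omega_{ij}(\zeta_i-\zeta_j)^2,\qquad\zeta\in\R^n.\eqno(2.3)$$
The kernel of $\Omega$ contains the $\zeta$ such that $\zeta_i$ is an affine function of $x_i$. They correspond to infinitesimal isometries. If the kernel contains nothing else, we say that $x$ is {\sl transversally nondegenerate}. For $d>p$, nondegeneracy in $\R^d$ means that both properties hold.

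\num{2.3}{Examples.} Let $n=3$ and $m_1=m_3=1$. By [AlF], the symmetric Euler configuration is degenerate on the line when $m_2=(2^b-2b)/(b-1)$. For a given $b$ this excludes at most one mass, and for a given mass it excludes finitely many $b$. If $b=3$ and the three masses are equal, every collinear configuration is central. Nurowski [Nur] found planar continua for $b=3,5,7,\dots$ Thus exceptional masses and exceptional exponents both exist.

\num{2.4}{Question.} Can a degeneracy persist on an open set of masses, or on an interval of exponents?

\sect{3. The results}

We first fix the exponent.

\num{3.1}{Theorem.} Let $n\geq2$ and let $b$ be transcendental. There is a closed subset of $\R_+^n$ of measure zero such that, for the masses outside this subset,

(i) for every $d$, every central configuration in $\R^d$ is nondegenerate in $\R^d$;

(ii) two central configurations with the same value of $\Phi$ are similar.

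\noindent For each $n$, the same is true for all but finitely many algebraic numbers $b$.

\medskip
We now fix the masses, with no genericity assumption. Two normalized central configurations are {\sl homometric} if, for every $\sigma>0$, the sum of the $m_im_j$ over the pairs with $s_{ij}=\sigma$ is the same for both.

\num{3.2}{Theorem.} For each $n\geq 2$ there is an integer $B(n)$ with the following property. Let $m\in\R_+^n$ be arbitrary. For all real $b$, with at most $B(n)$ exceptions,

(i) every central configuration, of any dimension, is nondegenerate in its span;

(ii) two normalized central configurations with the same value of $\Phi$ are homometric.

\num{3.3}{Corollary.} For any positive masses and for all but at most $B(n)$ values of $b$, the normalized potential is a Morse function on the space of planar configurations modulo direct similarities. It has finitely many critical points.

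\medskip
In particular, for given masses, the Morse property holds for all large $|b|$, and for all $b\neq-2$ close enough to $-2$. The lower bounds which Morse theory gives for the number of planar central configurations (see [Mo1], [Ham]) take this property as a hypothesis.

\num{3.4}{About the critical values.} If $b<-1$, $\Phi$ has a minimum in each dimension $d$. In the situation of Theorem 3.1 the minimizing configuration is unique up to similarity. Iturriaga and Maderna [ItM] proved such a generic uniqueness for the Newtonian problem on the line.

In Theorem 3.2 we cannot replace ``homometric'' by ``similar after a relabeling''. There are two non-isomorphic strongly regular graphs with parameters $(16,6,2,2)$. For each of them, project the standard basis of $\R^{16}$ on the eigenspace of the adjacency matrix with eigenvalue $2$. We get $16$ points in $\R^6$ with two mutual distances, one for the edges and one for the non-edges. They satisfy $\sum_j x_j=0$, and the neighbors of $x_i$ add up to $2x_i$. So, with equal masses, both configurations are central for every $b$. They are homometric, and no relabeling makes them similar.

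\medskip
Theorem 3.2 (i) is a case of a general statement. Let $N$ be any positive integer. We call {\sl piece} a set
$$X=\{s\in O:\ g_1(s)=\dots=g_q(s)=0\},$$
where $O\subset\R_+^N$ is open and semialgebraic, and the $g_i$ are real polynomials whose gradients are independent at each point of $X$. A product of two pieces is a piece.

\num{3.5}{Theorem.} Let $X\subset\R_+^N$ be a piece, $f$ a real polynomial, and $c_1,\dots,c_N$ positive numbers. For all but finitely many $\alpha\neq0$, all the critical points on $X$ of
$$F(s)=\frac1\alpha\sum_e c_es_e^\alpha-f(s)\eqno(3.1)$$
are nondegenerate.

\sect{4. The formulas}

\noindent 4.1. {\sl Configurations form pieces.} The vector $s=(s_e)$ determines a configuration up to isometry. Consider the configurations of dimension $p$ such that $x_1,\dots,x_{p+1}$ are affinely independent. The Gram matrix of the $x_i-x_1$, $i\geq2$, has the entries $(s_{1i}+s_{1j}-s_{ij})/2$, with $s_{ii}=0$. These entries are linear coordinates on $\R^N$. Write this matrix in blocks $G_{11}$, $G_{12}$, $G_{21}$, $G_{22}$, where $G_{11}$ has size $p$. Our configurations are described by
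$$s\in\R_+^N,\qquad G_{11}>0,\qquad \det(G_{11})\,(G_{22}-G_{21}G_{11}^{-1}G_{12})=0.$$
Differentiating with respect to $G_{22}$, we see that this is a piece $X$. The map $x\mapsto s$ is a submersion onto $X$ whose fibers are the orbits of the isometry group of $\R^p$. As coordinates on $X$ we may take the squared edges of the simplex $x_1,\dots,x_{p+1}$, and the positions $x_j\in\R^p$, $j>p+1$, in an orthonormal frame attached to this simplex.

Varying $p$ and the choice of the $p+1$ bodies, we cover all the configurations by finitely many pieces. The normalized central configurations are the critical points of $(3.1)$ on these pieces, with $f=J$. Nondegeneracy on the piece is nondegeneracy in the span.

\num{4.2}{The Hessian on a piece.} Put $a_e=c_es_e^\alpha$. A point $s\in X$ is critical for $(3.1)$ if there are multipliers $\lambda_i$ such that
$$\frac{a_e}{s_e}-\frac{\partial f}{\partial s_e}=\sum_i\lambda_i\frac{\partial g_i}{\partial s_e}\qquad\hbox{for all }e.\eqno(4.1)$$
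The Hessian is the restriction to $T_sX$ of
$$(\alpha-1)\operatorname{diag}(a_e/s_e^2)-f''-\sum_i\lambda_ig_i''.\eqno(4.2)$$
Let us stay where a given $q\times q$ minor $\delta(s)$ of $(\partial g_i/\partial s_e)$ is not zero. Cramer's rule gives the $\lambda_i$ and a basis of $T_sX$ as rational functions of $(s,a)$, whose denominators are products of powers of $\delta$ and of the $s_e$. In this basis the determinant of the Hessian is
$$\Delta=\Delta_0(s,a)\,\alpha^{N-q}+\Delta_1(s,a)\,\alpha^{N-q-1}+\dots+\Delta_{N-q}(s,a).\eqno(4.3)$$
The $\Delta_i$ are rational functions with denominators of the same type. The leading coefficient $\Delta_0$ is a Gram determinant for the positive definite form $\operatorname{diag}(a_e/s_e^2)$. Thus $\Delta_0>0$.

\num{4.3}{Balanced triples.} Let $X$ be a piece of configurations. We will need to forget the relation $t_e=s_e^\beta$. Let $(m,s,t)$ be any point of $\R_+^n\times X\times\R_+^N$, and put $\omega_e=c_e(t_e-1)$ and $a_e=c_es_et_e$. We say that $(m,s,t)$ is {\sl balanced} if
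$$\sum_e\omega_e\,ds_e=0\quad\hbox{on }T_sX.\eqno(4.4)$$
This is $(4.1)$ with $f=J$, and it is expressed by the vanishing of some minors, which are polynomials in $(m,s,t)$. For a balanced triple, $(2.2)$ defines a quadratic form $H$ on $T_sX$ which does not depend on the coordinates, and which coincides with $(4.2)$. Formula $(2.3)$ still defines $\Omega$. For fixed $\alpha$, and where $\delta\neq0$, the degeneracy of $H$ is a polynomial equation in $(m,s,t)$. The transversal degeneracy is also a polynomial equation. It is the vanishing of the determinant of $\Omega$ on the subspace $\zeta_1=\dots=\zeta_{p+1}=0$.

\num{4.4}{An inequality.} Let the $x_i$ be distinct points, and let the real numbers $\theta_i$, not all zero, satisfy $\sum\theta_i=0$ and $\sum\theta_ix_i=0$. Expanding the scalar products, we find
$$\sum_{i<j}\theta_i\theta_js_{ij}=0,\qquad\sum_{i<j}\theta_i\theta_j\,ds_{ij}=0,\eqno(4.5)$$
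the second identity being true for any infinitesimal motion of the points. In contrast,
$$\sum_{i<j}\theta_i\theta_js_{ij}\log s_{ij}>0.\eqno(4.6)$$
This is classical in interpolation theory (see [Mic]). To prove it, we use
$$s\log s=\int_0^\infty\bigl(\exp(-\tau s)-1+s(1-\exp(-\tau))\bigr)\frac{d\tau}{\tau^2}.$$
Indeed, both sides vanish at $s=0$ and $s=1$ and have the second derivative $1/s$. So twice the left hand side of $(4.6)$ is $\int_0^\infty\sum_{i,j}\theta_i\theta_j\exp(-\tau s_{ij})\,\tau^{-2}d\tau$. The integrand is positive, because the Gaussian kernel is strictly positive definite.

\sect{5. The proofs}

\noindent 5.1. {\sl Two known theorems.} The first is Ax's theorem ([Ax], Theorem 3). {\sl Let $\varphi_1,\dots,\varphi_r$ be real analytic functions on an open box, linearly independent over $\Q$ modulo the constants. Then}
$$\td_\R\R(\varphi_1,\dots,\varphi_r,\exp\varphi_1,\dots,\exp\varphi_r)\geq r+\operatorname{rank}(d\varphi_1,\dots,d\varphi_r).$$
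Here and below, all the fields are subfields of the field of fractions of the real analytic functions on the box.

The second is Wilkie's theorem [Wil] that the real exponential field is o-minimal. A set is {\sl definable} if it is given by a first order formula built from real constants, polynomials, the exponential and inequalities. We use the following standard consequences (see [Dri], and [DrM] for the analyticity).

(a) A definable set has finitely many connected components. If it has an empty interior, its closure has measure zero.

(b) In a definable family of finite sets, the cardinalities are bounded.

(c) If the projection of a definable set has a non-empty interior, this projection has an analytic section over some open box.

By the formulas of \S4, all the conditions in our theorems are definable, jointly in $s$, $m$ and $\alpha$.

\num{5.2}{Branches.} A {\sl branch} is an analytic map from an open box of parameters to a piece $X$, whose value $s$ is always a critical point of $(3.1)$. We consider two types.

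{\sl Type A.} The parameter is $\alpha$. The $c_e$ and $f$ are fixed. We put $C=\R$.

{\sl Type B.} The parameter is $m\in\R_+^n$, and $\alpha$ is a fixed transcendental number. The piece is a piece of configurations, or a product of two such pieces. Each $c_e$ is the corresponding $m_im_j$, and $f=\sum c_es_e$. We put $C=\R(m_1,\dots,m_n)$.

The number of parameters, $1$ or $n$, is denoted by $\nu$. We always shrink the box so that some minor $\delta$ of 4.2 does not vanish on the branch. A branch in a product is a pair of branches.

Consider the additive group generated by the functions $\log s_e$. In type B, and only in this type, we take it modulo the constants. This group is free, of some rank $k$. Let $y_1,\dots,y_k$ be integer combinations of the $\log s_e$ which form a basis. We put
$$Y_j=\exp(y_j),\qquad Z_j=\exp(\alpha y_j),\qquad \log s_e=\kappa_e+n_e\cdot y.$$
The vectors $n_e$ generate $\Z^k$. The $\kappa_e$ are real constants, and they are zero in type A. Thus
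$$s_e=\exp(\kappa_e)\,Y^{n_e},\qquad a_e=c_e\exp(\alpha\kappa_e)\,Z^{n_e},\eqno(5.1)$$
where $\exp(\alpha\kappa_e)$ is a real constant in both types. We will study the fields
$$K=C(s,a)=C(Y,Z),\qquad K_0=C(a)=C(Z).$$

\num{5.3}{Lemma.} $\td_\R K(\alpha)\geq k+\nu$.

\pf{Proof.} We may assume $k\geq1$. In type B, let $\ell$ be the list of the functions $\log m_i$. In type A, let $\ell$ be the empty list. Call $r$ the length of $\ell$, and $\mathcal L$ the $\Q$-vector space spanned by $\ell$ and the real constants.

Consider the pairs $(u,u')\in\Q^k\times\Q^k$ such that $u\cdot y+\alpha u'\cdot y\in\mathcal L$. They form a vector space of some dimension $\rho$. A basis of this space gives a system
$$(P+\alpha Q)y=\psi,\qquad\psi\in\mathcal L^\rho,\eqno(5.2)$$
where the rational matrix $(P,Q)$ has $\rho$ independent rows.

We claim that $P+\alpha Q$ has rank $\rho$ over $\Q(\alpha)$. If not, there are row vectors $w_0,\dots,w_h\in\Q^\rho$, with $w_h\neq0$, such that $\sum_j\alpha^jw_j(P+\alpha Q)=0$. In both types $\alpha$ is transcendental over $\Q$. So $w_hQ=0$, and consequently $w_hP\neq0$. From $(5.2)$ we get
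$$\sum_j\alpha^j\,w_j\psi=0,\qquad w_h\psi=w_hPy.$$
In type A the $w_j\psi$ are constants and $\alpha$ is the variable, so $w_hPy=0$. In type B the coefficient of each $\log m_i$ in the first identity is a rational polynomial in $\alpha$. It must be the zero polynomial, so $w_hPy$ is constant. In both types this contradicts the choice of $y$. The claim is proved.

By the claim, the field $E=K(\alpha,\ell,y)$ has a transcendence degree at most $r+k-\rho$ over $K(\alpha)$. On the other hand, among the functions $\ell_i$, $y_j$, $\alpha y_j$ we can choose $r+2k-\rho$, including all the $\ell_i$, which are independent over $\Q$ modulo the constants. They belong to $E$, and so do their exponentials. Their differentials have rank $\nu$. This is clear in type B, and in type A it is because $y_1$ and $\alpha y_1$ are not both constant. Ax's theorem gives $\td_\R E\geq r+2k-\rho+\nu$. We subtract. QED

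\num{5.4}{Proposition.} For any branch, $\td_CK=k$. In type A, $\alpha$ is transcendental over $K$. If moreover the branch satisfies an identity
$$\sum_e h_es_e=h_0,\eqno(5.3)$$
where $h_0$ and the $h_e$ are in $K_0$ and the $h_e$ are positive functions, then $Z_1,\dots,Z_k$ are algebraically independent over $C$.

\pf{Proof.} To a derivation $\partial$ of $K$ which vanishes on $C$ we associate the vector $(\xi,\eta)\in K^k\times K^k$ with $\xi_j=\partial Y_j/Y_j$ and $\eta_j=\partial Z_j/Z_j$. This vector determines $\partial$. So these vectors form a subspace $T$ of dimension $\td_CK$.

Applying $\partial$ to $g_i(s)=0$ and using $(4.1)$, we get
$$\sum_e a_e\frac{\partial s_e}{s_e}=\partial\bigl(f(s)\bigr).\eqno(5.4)$$
Let $\partial'$ be a second derivation. We apply $\partial$ to the identity $(5.4)$ for $\partial'$, we antisymmetrize, and we subtract the identity $(5.4)$ for $[\partial,\partial']$. What remains is
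$$\sum_e\frac{\partial a_e\,\partial's_e-\partial'a_e\,\partial s_e}{s_e}=0.$$
By $(5.1)$ this reads
$$\eta\cdot\Gamma\xi'-\eta'\cdot\Gamma\xi=0,\qquad\hbox{where}\quad\Gamma=\sum_e a_e\,n_en_e^{\rm T}.\eqno(5.5)$$
The $a_e$ are positive and the $n_e$ generate $\Z^k$. So the matrix $\Gamma$, whose entries are in $K_0$, is positive definite at each point of the box. Hence $(5.5)$ says that $T$ is isotropic for a symplectic form on $K^{2k}$, and $\td_CK\leq k$. Comparing with Lemma 5.3 we obtain the first two assertions. We also see that $T$ is equal to its symplectic orthogonal.

Suppose that the $Z_j$ are algebraically dependent over $C$. Differentiating a relation of lowest degree, we find a non-zero $\pi\in K_0^k$ such that $\pi\cdot\eta=0$ for all $(\xi,\eta)\in T$. Put $\xi^0=\Gamma^{-1}\pi\in K_0^k$. The vector $(\xi^0,0)$ is orthogonal to $T$, so it belongs to $T$. The corresponding derivation vanishes on $K_0$ and sends $s_e$ to $(n_e\cdot\xi^0)s_e$. We apply it twice to $(5.3)$:
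$$\sum_e h_e(n_e\cdot\xi^0)^2s_e=0.$$
Each term is a non-negative function. So all the $n_e\cdot\xi^0$ vanish, and $\xi^0=0$. This is a contradiction. QED

\pf{Proof of Theorem 3.5.} Suppose that there is a degenerate critical point for infinitely many $\alpha$. By 5.1 (a) and (c), there is a branch of type A made of degenerate critical points. Along this branch $(4.3)$ vanishes. The $\Delta_i(s,a)$ are in $K$ and $\Delta_0\neq0$, so $\alpha$ is algebraic over $K$. This contradicts Proposition 5.4. QED

\pf{Proof of Theorem 3.2.} We fix the masses. By Theorem 3.5 and 4.1, (i) fails for finitely many $b$ only. Suppose that (ii) fails for infinitely many $b$. Then there is a branch $(s,s')$ of type A in a product of two pieces of configurations, such that $U(s)=U(s')$ while $s$ and $s'$ are never homometric. The normalization gives
$$J(s)+J(s')=U(s)+U(s'),\eqno(5.6)$$
which is an identity of the form $(5.3)$. So the $Z_j$ are algebraically independent. The equality $U(s)=U(s')$ reads $\sum c_eZ^{n_e}=\sum c_eZ^{n'_e}$, and it is therefore an identity between Laurent polynomials. For each $u\in\Z^k$, the sum of the $c_e$ with $n_e=u$ equals the sum of the $c_e$ with $n'_e=u$. As $s_e=Y^{n_e}$ and $s'_e=Y^{n'_e}$, the two configurations are homometric. This is a contradiction.

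So the set of exceptional $b$ is finite for each $m$. By 5.1 (b), its cardinality has a bound $B(n)$. QED

\pf{Proof of Corollary 3.3.} It remains to see that a collinear central configuration $x_1<\dots<x_n$ is transversally nondegenerate. We recall Conley's argument (see [Mo1]). Suppose that $\zeta\in\ker\Omega$ is not an affine function of $x$. Adding a multiple of $x$, we may assume that $\zeta_1\leq\dots\leq\zeta_n$ and that $\zeta_j=\zeta_{j+1}$ for some $j$. The difference of the equations $\sum_{l\neq i}m_l(t_{il}-1)(\zeta_i-\zeta_l)=0$ for $i=j+1$ and $i=j$ is
$$\sum_{l\neq j,j+1}m_l(t_{j+1,l}-t_{jl})(\zeta_j-\zeta_l)=0.$$
As $s\mapsto s^\beta$ is strictly monotone, each term has the sign of $\beta$, unless $\zeta_l=\zeta_j$. So $\zeta$ is constant, a contradiction. Finally, the critical points on each piece form a discrete definable set, which is finite by 5.1 (a). QED

\medskip
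In type B the exponent is a constant, and $(4.3)$ gives no contradiction. The next lemma replaces this argument. It allows us to keep the configuration fixed and to move the masses anywhere, without losing any algebraic relation.

\num{5.5}{Lemma.} Consider a branch of type B in a piece of configurations $X$. There are a point $s^0$ of the branch and a subspace $D\subset\R^N$ with the three properties below. For $m\in\R_+^n$, let $v(m)$ be the point of the affine space $\mathcal A=\beta\log s^0+D$ which minimizes
$$\Psi_m(v)=\sum_e c_es^0_e\bigl(\exp(v_e)-v_e\bigr),$$
and put $t_e(m)=\exp(v_e(m))$.

(i) For each $\xi\in D$, the vector $(s^0_e\xi_e)$ is tangent to $X$ at $s^0$.

(ii) Any real polynomial in $(m,s,t)$ which vanishes on the branch, where $t_e=s_e^\beta$, vanishes at $(m,s^0,t(m))$ for every $m\in\R_+^n$.

(iii) The function $v(m)$ is bounded on $\R_+^n$.

\pf{Proof.} The function $\Psi_m$ is proper and its Hessian is positive definite. So it has exactly one critical point on any affine subspace, and this point depends analytically on $m$ and on the translations of the subspace. (This is the argument of Birch's theorem in statistics [Bir].)

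Let $W$ be the Zariski closure of the branch in the real space of the $(m,s,t)$. It is irreducible and its function field is $K$. By Proposition 5.4 its dimension is $n+k$. The branch is Zariski dense in $W$. So it contains a point $w^0=(m^0,s^0,t^0)$ near which $W$ is an analytic manifold of dimension $n+k$ on which the map $\log s$ has constant rank. Let $D$ be the image of the differential of this map at $w^0$. The equations of $X$ hold on $W$, and this gives (i).

Let $S=\{(n_e\cdot\eta)_e:\eta\in\R^k\}$. It is a rational subspace of $\R^N$ of dimension $k$. If an integer vector $u$ is orthogonal to $S$, the monomials $s^u$ and $t^u$ are constant on the branch, and thus on $W$ near $w^0$. So $D\subset S$, and $\log t\in\beta\log s^0+S$ on $W$ near $w^0$.

Let $\Sigma$ be the set of the $(m,v)$ such that $v\in\beta\log s^0+S$ and $v$ minimizes $\Psi_m$ on $v+D$. The second condition reads
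$$\sum_e c_es_e^0\bigl(\exp(v_e)-1\bigr)\xi_e=0\qquad\hbox{for all }\xi\in D.\eqno(5.7)$$
By our first remark, $\Sigma$ is an analytic manifold of dimension $n+k-\dim D$. Near $w^0$, the fiber $W\cap\{s=s^0\}$ is a manifold of this same dimension. Its points are balanced, since this is a polynomial condition which holds on the branch. By $(4.4)$ and (i) they satisfy $(5.7)$, with $v=\log t$. So the fiber is contained in $\Sigma$, and it contains a neighborhood of $(m^0,\log t^0)$ in $\Sigma$. In particular $t(m^0)=t^0$, and $(m,s^0,t(m))\in W$ for $m$ near $m^0$. As $t(m)$ is analytic on $\R_+^n$, we obtain (ii).

Suppose that $|v(m)|$ tends to infinity along a sequence of masses. We may assume that the sign of each $v_e$, which is $+$, $0$ or $-$, is constant along the sequence, and that $v/|v|$ tends to a unit vector $\xi$. Then $\xi\in D$, and each non-zero $\xi_e$ has the sign of $v_e$, which is also the sign of $\exp(v_e)-1$. So the sum $(5.7)$ is positive at any term of the sequence. This contradiction proves (iii). QED

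\pf{Proof of Theorem 3.1.} Let $b$ be transcendental. By 5.1 (a), it is enough to prove that the masses for which (i) or (ii) fails form a set with empty interior. By 5.1 (c), we have to exclude three kinds of branches of type B.

{\sl First, two distinct configurations with the same potential.} Let $(s,s')$ be a branch in a product of two pieces, with $s\neq s'$ and $U(s)=U(s')$. By $(5.6)$ and Proposition 5.4, the $m_i$ and the $Z_j$ are algebraically independent over $\R$. By $(5.1)$, each $s_e^\alpha$ and each $(s'_e)^\alpha$ is a real multiple of a monomial in $Z$. So we may identify the coefficients of $m_im_j$ in $U(s)=U(s')$. We get $s=s'$, a contradiction.

{\sl A limit which we use in the two other cases.} Consider a branch in the piece $X$ of 4.1, relabeling the bodies if necessary. We take $s^0$, $D$, $\mathcal A$ and $t(m)$ from Lemma 5.5. From now on $x_1,\dots,x_n\in\R^p$ is a fixed configuration with squared distances $s^0$. The index $l$ runs from $1$ to $p+1$, and the index $j$ from $p+2$ to $n$. We call the pairs $\{l,l'\}$ {\sl inner}, and the pairs $\{j,l\}$ {\sl mixed}. We choose the masses
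$$m_l=\mu_l,\qquad m_j=\varepsilon,$$
where $\mu\in\R_+^{p+1}$. By 5.5 (iii), we can let $\varepsilon\to0$ along a sequence such that $t(m)$ tends to some $t^*\in\R_+^N$. We have $\log t^*\in\mathcal A$, and $t^*$ has a bound which does not depend on $\mu$.

By 5.5 (ii), the triple $(m,s^0,t(m))$ is balanced. We write $(4.4)$ in the coordinates of 4.1. The coordinate $s_e$ of an inner pair gives $\omega_e=O(\varepsilon)$. The coordinate $x_j$ gives an equation which we divide by $\varepsilon$. At the limit,
$$t^*_e=1\ \hbox{ for the inner pairs},\qquad\sum_l\mu_l(t^*_{jl}-1)(x_j-x_l)=0\ \hbox{ for each }j.\eqno(5.8)$$

{\sl Second, a transversally degenerate branch.} By 5.5 (ii), the form $\Omega$ of the triple $(m,s^0,t(m))$ is degenerate on the subspace $\zeta_1=\dots=\zeta_{p+1}=0$. On this subspace,
$$\frac{\Omega(\zeta)}{2\varepsilon}\to\sum_j\Bigl(\sum_l\mu_l(t^*_{jl}-1)\Bigr)\zeta_j^2.$$
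So $\sum_l\mu_l(t^*_{jl}-1)=0$ for some $j$. By $(5.8)$ and the affine independence of the $x_l$, we get $t^*_{jl}=1$ for every $l$. Thus $\log t^*_e=0$ for all the pairs of the $p+2$ bodies $1,\dots,p+1,j$. Let $\theta$ be a non-trivial affine dependence between these bodies. We write $\log t^*=\beta\log s^0+\xi$ with $\xi\in D$. Summing over the pairs of these bodies, we get
$$0=\beta\sum_{i<i'}\theta_i\theta_{i'}s^0_{ii'}\log s^0_{ii'}+\sum_{i<i'}\theta_i\theta_{i'}s^0_{ii'}\xi_{ii'}.$$
The last sum is zero by 5.5 (i) and $(4.5)$. This contradicts $(4.6)$.

{\sl Third, a branch which is degenerate in its span.} By 5.5 (ii), the form $H$ of the triple $(m,s^0,t(m))$ is degenerate. We write $(2.2)$ in the coordinates of 4.1. The block of the inner coordinates tends to the invertible matrix $\beta\operatorname{diag}(c_e/s^0_e)$. The entries which couple an inner coordinate with an $x_j$ are $O(\varepsilon)$. The block of the $x_j$, divided by $\varepsilon$, tends to the block diagonal matrix with blocks
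$$H_j=\sum_l\mu_l\Bigl(4\beta t^*_{jl}\frac{(x_j-x_l)(x_j-x_l)^{\rm T}}{s^0_{jl}}+2(t^*_{jl}-1)\,{\rm Id}\Bigr).$$
We divide the rows of the $x_j$ by $\varepsilon$ and pass to the limit in $\det H=0$. The limit matrix is block triangular, and we obtain
$$\prod_j\det H_j=0\qquad\hbox{for every }\mu\in\R_+^{p+1}.\eqno(5.9)$$
If $n=p+1$ the product is empty and this is already absurd.

We check that the $t^*_{jl}$ are analytic functions of $\mu$. Let $\mathcal A_0$ be the set of the points of $\mathcal A$ whose inner coordinates vanish. It contains $\log t^*$. Let $\mathcal A_1$ be its projection on the mixed coordinates. This affine space does not depend on $\mu$. In $(5.7)$ we take any $\xi\in D$ whose inner coordinates vanish, we divide by $\varepsilon$ and we pass to the limit. We find that $(\log t^*_{jl})$ is a critical point on $\mathcal A_1$ of
$$\sum_{j,l}\mu_ls^0_{jl}\bigl(\exp(v_{jl})-v_{jl}\bigr).$$
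As in Lemma 5.5, this critical point is unique and is analytic in $\mu$.

So one of the factors of $(5.9)$, say $\det H_j$, vanishes for every $\mu$. At least one barycentric coordinate of $x_j$ in the simplex $x_1,\dots,x_{p+1}$ is not zero. Let $l_0$ be its index. The vectors $x_j-x_l$, $l\neq l_0$, form a basis of $\R^p$. We take $\mu_l=1$ for $l\neq l_0$ and we let $\mu_{l_0}\to0$. As $t^*$ is bounded, $(5.8)$ shows that $t^*_{jl}\to1$ for $l\neq l_0$. Consequently
$$H_j\to4\beta\sum_{l\neq l_0}\frac{(x_j-x_l)(x_j-x_l)^{\rm T}}{s^0_{jl}},$$
which is invertible. This contradiction ends the proof for a transcendental $b$.

Finally, consider the set of the $b$ such that (i) or (ii) fails on a set of masses with non-empty interior. It is definable and contains no transcendental number, hence no interval. By 5.1 (a) it is finite. QED

\sect{6. Other quasi-polynomial systems}

The proof of Theorem 3.2 uses little about the $n$-body problem. We give two other applications of it.

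\num{6.1}{Points on a sphere.} The Riesz energy of $n$ distinct points of the unit sphere of $\R^d$ is $U=\sum_{i<j}|x_i-x_j|^{-\sigma}$.

\num{6.2}{Theorem.} Fix $n$ and $d$. For all but finitely many real $\sigma$, every critical configuration which spans $\R^d$ is nondegenerate modulo the orthogonal group. Moreover, two critical configurations with the same energy, in particular two minimizers, have the same mutual distances with the same multiplicities.

\pf{Proof.} We take $\alpha=-\sigma/2$, $c_e=1$ and $f=0$. The Gram matrix of the $x_i$ has the entries $1-s_{ij}/2$. The configurations whose linear span has $x_1,\dots,x_p$ as a basis are described by the equations of 4.1, applied to this matrix. The gradients are still independent. Each off-diagonal equation is the only one to involve its entry of $G_{22}$. Each diagonal equation involves one column of $G_{12}$, and has a non-zero derivative with respect to it. So we have finitely many pieces, and Theorem 3.5 gives the first assertion.

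At a critical configuration, $\sum_{j\neq i}a_{ij}s_{ij}^{-1}(x_i-x_j)=\chi_ix_i$ for some $\chi_i$. The scalar product with $x_i$ gives $\chi_i=\frac12\sum_{j\neq i}a_{ij}>0$. Summing over $i$ we get $\sum\chi_ix_i=0$. Hence
$$\sum_{i<j}\chi_i\chi_js_{ij}=\Bigl(\sum_i\chi_i\Bigr)^2.$$
For a pair of branches, the sum of the two identities has the form $(5.3)$. We use it instead of $(5.6)$ in the proof of Theorem 3.2 (ii). QED

\num{6.3}{Fixed charges.} Let positive charges $c_e$ be placed at points $z_e$ which affinely span $\R^d$. The equilibria of a test charge are the critical points of $\sum c_e|x-z_e|^{-\sigma}$. The bounds in [GNS] concern nondegenerate equilibria. For the Coulomb law, the finiteness of the set of equilibria was recently proved in [EnP]. The vector $(|x-z_e|^2)_e$ is an injective affine function of $(x,|x|^2)$. So it describes a piece when $x$ avoids the charges. Theorem 3.5 gives the following. {\sl For any such system of charges, all the equilibria are nondegenerate, except for finitely many $\sigma$.}

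\sect{7. Open questions on central configurations}

\noindent 7.1. {\sl The Newtonian exponent.} For each $n$, Theorem 3.1 leaves out a finite set of algebraic exponents. Does this set contain $b=-2$? Our method cannot tell. If $\alpha$ is rational, the $Z_j$ are algebraic over the $Y_j$ and Lemma 5.3 fails. We would also like to know whether this set can contain an irrational number.

\num{7.2}{Flat configurations in space.} Theorem 3.2 gives nondegeneracy in the span, while Theorem 3.1 also gives transversal nondegeneracy. Our proof of the latter moves the masses. Can a planar central configuration with fixed masses be transversally degenerate on a whole interval of exponents? A negative answer would extend Corollary 3.3 to nondegeneracy in $\R^3$.

\num{7.3}{Equal masses.} The homometric configurations of 3.4 have dimension $6$. Are there such pairs in the plane, or on the two-dimensional sphere, which persist on an interval of exponents? If there are none, the minimizer in these problems is unique, up to isometry, scaling and relabeling, for all but finitely many exponents.

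\sect{References}

\noindent[AlF] A. Albouy, Y. Fu, {\sl Euler configurations and quasi-polynomial systems}, Regul.\ Chaotic Dyn.\ 12 (2007) pp.\ 39--55

\noindent[AlK] A. Albouy, V. Kaloshin, {\sl Finiteness of central configurations of five bodies in the plane}, Ann.\ of Math.\ 176 (2012) pp.\ 535--588

\noindent[AmR] C. Am\'endola, J.I. Rodriguez, {\sl A ridgeline correspondence criterion: the number of modes of a Gaussian mixture is finite}, arXiv:2608.28558 (2026)

\noindent[Ax] J. Ax, {\sl On Schanuel's conjectures}, Ann.\ of Math.\ 93 (1971) pp.\ 252--268

\noindent[Bir] M.W. Birch, {\sl Maximum likelihood in three-way contingency tables}, J.\ Roy.\ Statist.\ Soc.\ B 25 (1963) pp.\ 220--233

\noindent[BKW] M. Bays, J. Kirby, A.J. Wilkie, {\sl A Schanuel property for exponentially transcendental powers}, Bull.\ London Math.\ Soc.\ 42 (2010) pp.\ 917--922

\noindent[Cha] J. Chazy, {\sl Sur certaines trajectoires du probl\`eme des $n$ corps}, Bull.\ Astron.\ 35 (1918) pp.\ 321--389

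\noindent[ChT] Z. Chen, Z. Tong, {\sl Finiteness of planar central configurations of five bodies for all positive masses: On Smale's sixth problem}, arXiv:2610.16107 (2026)

\noindent[Dri] L. van den Dries, {\sl Tame topology and o-minimal structures}, Cambridge University Press (1998)

\noindent[DrM] L. van den Dries, C. Miller, {\sl On the real exponential field with restricted analytic functions}, Israel J.\ Math.\ 85 (1994) pp.\ 19--56

\noindent[EnP] A. Enciso, D. Peralta-Salas, {\sl The finiteness conjecture for equilibria of electric fields generated by point charges of one sign}, arXiv:2609.03965 (2026)

\noindent[GNS] A. Gabrielov, D. Novikov, B. Shapiro, {\sl Mystery of point charges}, Proc.\ London Math.\ Soc.\ 95 (2007) pp.\ 443--472

\noindent[Ham] M. Hampton, {\sl Planar $N$-body central configurations with a homogeneous potential}, arXiv:1810.13011 (2018)

\noindent[HaM] M. Hampton, R. Moeckel, {\sl Finiteness of relative equilibria of the four-body problem}, Invent.\ math.\ 163 (2006) pp.\ 289--312

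\noindent[HuS] X. Huangfu, H. Shen, {\sl Planar central configurations of four equal masses: classification and Morse indices}, arXiv:2611.06465 (2026)

\noindent[ItM] R. Iturriaga, E. Maderna, {\sl Generic uniqueness of the minimal Moulton central configuration}, arXiv:1406.6887 (2014)

\noindent[Kho] A.G. Khovanskii, {\sl Fewnomials}, Transl.\ Math.\ Monographs 88, American Math.\ Society (1991)

\noindent[LiL] K. Liu, Y. Liu, {\sl Finiteness of planar central configurations of five bodies with positive masses}, arXiv:2610.28168 (2026)

\noindent[Mic] C.A. Micchelli, {\sl Interpolation of scattered data: distance matrices and conditionally positive definite functions}, Constr.\ Approx.\ 2 (1986) pp.\ 11--22

\noindent[Mo1] R. Moeckel, {\sl On central configurations}, Math.\ Z.\ 205 (1990) pp.\ 499--517

\noindent[Mo2] R. Moeckel, {\sl Generic finiteness for Dziobek configurations}, Trans.\ Amer.\ Math.\ Soc.\ 353 (2001) pp.\ 4673--4686

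\noindent[Mou] F.R. Moulton, {\sl The straight line solutions of the problem of $n$ bodies}, Ann.\ of Math.\ 12 (1910) pp.\ 1--17

\noindent[Nur] P. Nurowski, {\sl Continuous families of central configurations for even-power homogeneous potentials}, arXiv:2610.04136 (2026)

\noindent[NWW] J. Natrup, Q. Wang, Y. Wang, {\sl Finiteness of non-degenerate central configurations of the planar $n$-body problem with a homogeneous potential}, arXiv:2502.20228 (2025)

\noindent[Pal] J.I. Palmore, {\sl Classifying relative equilibria.\ II}, Bull.\ Amer.\ Math.\ Soc.\ 81 (1975) pp.\ 489--491

\noindent[Sm1] S. Smale, {\sl Topology and mechanics.\ II}, Invent.\ math.\ 11 (1970) pp.\ 45--64. See also {\sl Problems on the nature of relative equilibria in celestial mechanics}, Lecture Notes in Math.\ 197 (1971) pp.\ 194--198

\noindent[Sm2] S. Smale, {\sl Mathematical problems for the next century}, Math.\ Intelligencer 20 (1998) pp.\ 7--15

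\noindent[Tom] T.S. Tomar, {\sl Smale's sixth problem for five bodies in the plane, with a proof formalized in Lean}, arXiv:2610.13100 (2026)

\noindent[Wil] A.J. Wilkie, {\sl Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J.\ Amer.\ Math.\ Soc.\ 9 (1996) pp.\ 1051--1094

\end{document}
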